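\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
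\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Time-periodic solutions of Navier--Stokes around Keplerian shear: sustained by critical layers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Keplerian shear in a channel is not globally stable at large Reynolds numbers. The same holds for every rotating plane Couette flow that is strictly stable by Rayleigh's criterion. The walls are impermeable and exert a constant stress. For suitable fixed spatial periods and every small viscosity $\nu$, we construct a smooth time-periodic solution, with no body force, at a distance of order $\nu^{1/2}$ from the laminar flow. It consists of neutral inertial waves, whose viscous losses are compensated through the critical layer of one of their beats. The proof rests on uniform estimates for an Orr--Sommerfeld system near critical layers, obtained by combining its inviscid and Airy parts.

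The construction also gives self-sustained motions of stably stratified Couette flow, at arbitrarily large Richardson numbers in two dimensions and at every positive Richardson number in three.
\end{abstract}

\tableofcontents

\section{Introduction}

We study the incompressible Navier--Stokes equations in a rotating channel,
\begin{equation}\label{NS}
\partial_t\bv+\bv\cdot\nabla\bv+f e_3\times\bv+\nabla p=\nu\Delta\bv,\qquad \nabla\cdot\bv=0,
\end{equation}
for $(x_1,y,x_3)\in\RR\times(-1,1)\times\RR$ and $0<\nu\ll1$. The walls are impermeable and exert a constant tangential stress:
\begin{equation}\label{BC}
v_2=0,\qquad \partial_yv_1=1,\qquad \partial_yv_3=0\qquad\text{on } y=\pm1.
\end{equation}
The Couette flow $ye_1$ is a steady solution, and its perturbations obey the free-slip condition. We always assume Rayleigh's stability condition
\begin{equation}\label{Ray}
f(f-1)>0.
\end{equation}
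The value $f=4/3$ gives the Keplerian shear, which is the local model of an accretion disc.

Whether a Keplerian shear can sustain a motion of its own, with no magnetic field or buoyancy, is a long-standing question. For $f=0$, Nagata \cite{Nagata} computed non-laminar steady states. Rincon, Ogilvie and Cossu \cite{ROC} continued such states to $f<0$, but could not continue them to $f>1$. In the Keplerian regime, perturbations decay in simulations \cite{BHS,LL,SHRA} and in experiments with controlled end effects \cite{JBSG}; see \cite{Mos} for a recent discussion. Among the open questions listed by Ji and Goodman \cite[Section 2]{JG} is whether the nonlinear stability of quasi-Keplerian flows can be proved mathematically. Rigorous stability results are available for small perturbations in the absence of walls \cite{CDW}. In the other direction, Deguchi \cite{Deg} and Deguchi and Dong \cite{DD} found, numerically and by formal asymptotics, linear instabilities of some Rayleigh-stable flows along curved no-slip walls. For the plane Keplerian flow, we know of no earlier construction of a non-decaying perturbation, rigorous or numerical.

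We shall show that global stability fails for \eqref{NS}--\eqref{BC}. For each $f$ satisfying \eqref{Ray} there is a periodic box in which, for all small $\nu$, the problem has a time-periodic solution with
$$
\|\bv(t)-ye_1\|_{L^2}\approx\nu^{1/2}\qquad\text{for all }t\in\RR.
$$

\subsection{Oblique perturbations}

We use the classical analogy between rotation and stratification \cite{Ver}. Consider the two-dimensional Boussinesq equations for a perturbation $\bu=(u,v)$, $\theta$ of the stratified Couette flow with Richardson number $J>0$:
\begin{equation}\label{Bous}
\begin{aligned}
(\partial_t+y\partial_x+\bu\cdot\nabla)\bu+ve_1-J\theta e_2+\nabla p&=\nu\Delta\bu,\qquad\nabla\cdot\bu=0,\\
(\partial_t+y\partial_x+\bu\cdot\nabla)\theta+v&=\nu\Delta\theta,\\
v=\partial_yu=\partial_y\theta&=0\qquad\text{on }y=\pm1.
\end{aligned}
\end{equation}
For $0<\vartheta<\pi/2$, put $\mathbf e=(\cos\vartheta,0,\sin\vartheta)$, $\mathbf e^\perp=(-\sin\vartheta,0,\cos\vartheta)$ and $x=x_1\cos\vartheta+x_3\sin\vartheta$. Suppose that $(u,v,\theta)$ solves \eqref{Bous} with viscosity $\nu/\cos\vartheta$ and with
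\begin{equation}\label{Jf}
J=f(f-1)\tan^2\vartheta.
\end{equation}
Then
\begin{equation}\label{lift}
\bv=ye_1+\big[\cos\vartheta\,(u\,\mathbf e+v\,e_2)+(f-1)\sin\vartheta\;\theta\,\mathbf e^\perp\big](t\cos\vartheta,x,y)
\end{equation}
solves \eqref{NS}--\eqref{BC}. Indeed, the linear terms of order zero acting on $\bw=\bv-ye_1$ are $(1-f)w_2e_1+fw_1e_2$. Their component along $\mathbf e^\perp$ gives the term $v$ in the equation for $\theta$. Their components along $(\mathbf e,e_2)$ are $\cos^2\vartheta\,[(v,-J\theta)+f(-v,u)]$, and $(-v,u)$ is the gradient of the stream function.

Since $\vartheta$ is free, it suffices to treat one value of $J$. We shall take it large, well inside the range $J>1/4$ of the Miles--Howard stability theorem \cite{Miles,Howard}.

\subsection{Neutral waves and their beats}

The stream function of an inviscid wave proportional to $e^{ik(x-ct)}$ solves the Taylor--Goldstein equation
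\begin{equation}\label{TG}
\cT\psi:=s^2(\partial_s^2-1)\psi+J\psi=0,\qquad s=k(y-c).
\end{equation}
For $J>1/4$ there are neutral waves with $|c|>1$; see \cite{CN} for the inviscid spectral theory. They have no critical layer, and viscosity damps them at a rate of order $\nu$.

We select two such waves, with wave numbers $\alpha$ and $2\alpha$ and a common speed $c>1$. They lock together by second-harmonic resonance, as Wilton's ripples do \cite{Wilton}. We add their mirror images, which have speed $-c$. The product of the second wave with the mirror image of the first has wave number $3\alpha$ and speed $c/3$. It therefore has a critical layer at $y=c/3$. The pseudo-energy of this forced wave is negative above the layer and positive below it. If the layer absorbs mainly from above, the neutral waves gain pseudo-energy, and their amplitude formally obeys
$$
\dot A\ \propto\ -\nu\Gamma A+GA^3,\qquad \Gamma>0,\quad G>0.
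$$
We shall prove that $G>0$ for suitable parameters, and that the balance $A^2=\nu\Gamma/G$ yields an exact solution.

Several of these ingredients are known in the physical literature. Absorption at a stratified critical layer is due to Booker and Bretherton \cite{BB}. Craik \cite{Craik} observed that interacting waves can draw energy from a shear through a critical layer; see also \cite{BG}. Critical layers forced by the beat of two regular modes were studied by Vanneste \cite{Van} for Rossby waves.

\subsection{Critical layers}

Consider a viscous perturbation with wave number $k>0$ and real speed $c$. Set $s=k(y-c)$, $\eps=\nu k^2$, $N=\sqrt J$ and $\Theta=N\theta$. The linearized equations with a source become
\begin{equation}\label{OS}
\begin{gathered}
\cA u+v+ip=F_1,\qquad \cA v-N\Theta+p'=F_2,\qquad \cA\Theta+Nv=F_3,\\
iu+v'=0\quad\text{in }I,\qquad v=u'=\Theta'=0\quad\text{on }\partial I,
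\end{gathered}
\end{equation}
where $I$ is an interval of length $2k$ and
$$
\cA=is-\eps\Delta,\qquad\Delta=\partial_s^2-1,
$$
is the Airy operator. We call \eqref{OS} the Orr--Sommerfeld system. Its critical layer lies at $s=0$ and has thickness $\delta=\eps^{1/3}$.

Our treatment is guided by the idea that Grenier and Nguyen \cite{GN}, following \cite{GGN}, used to construct the Green function of the Orr--Sommerfeld equation. The slow part of the solution is propagated by the inviscid equation, and its singularity is smoothed at the scale $\delta$ by the Airy operator. Here the Taylor--Goldstein equation replaces the Rayleigh equation, and we work on the continuous spectrum itself. Inside the layer the coupling is not small, and a weighted energy estimate takes the place of their iteration.

\subsection{Notation}

We look for solutions that are $2\pi$-periodic in $\tau=\omega t$ and $2\pi/\alpha$-periodic in $x$. For such fields, $\int$ and $\la\cdot,\cdot\ra$ denote the mean in $(\tau,x)$ followed by the integral in $y$. The mode $(j,n)$ is the coefficient of $e^{i(j\alpha x-n\tau)}$.

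A real field $U=(u,v,\theta)$ is \emph{admissible} if $\nabla\cdot\bu=0$, $v=0$ on the walls, and
\begin{equation}\label{sym}
U(\tau,-x,-y)=-U(\tau,x,y).
\end{equation}
Then $\bu=(\partial_y\psi,-\partial_x\psi)$ with $\psi=0$ on both walls, and we write $\zeta=\Delta\psi$. Put
$$
\cF_\omega(U)=(\omega\partial_\tau+y\partial_x)U+(v,-J\theta,v)+\bu\cdot\nabla U.
$$
Since \eqref{Bous} respects the symmetry \eqref{sym}, an admissible $U$ is a weak solution if and only if
\begin{equation}\label{weak}
\la\cF_\omega(U),\Phi\ra+\nu\la\nabla U,\nabla\Phi\ra=0\qquad\text{for all smooth admissible }\Phi.
\end{equation}
Equations for fields are always understood to be tested against admissible fields. If $\Phi$ has stream function $\chi$ and third component $\gamma$, then
\begin{equation}\label{vort}
\la\cF_\omega(U),\Phi\ra=\int-(D_U\zeta+J\partial_x\theta)\chi+\gamma\,D_U(y+\theta),
\end{equation}
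where $D_U=\omega\partial_\tau+(ye_1+\bu)\cdot\nabla$.

Finally, let $(RU)(\tau,x,y)=(u,-v,\theta)(-\tau,-x,y)$. We call $U$ \emph{$R$-even} if $RU=U$, and \emph{$R$-odd} if $RU=-U$. The two classes are orthogonal, and $\cF_\omega(RU)=-R\cF_\omega(U)$. An admissible field is $R$-even exactly when the modes of $\psi$ and $\theta$ are real.

\section{Main results}

\subsection{Estimates for Orr--Sommerfeld}

In connection with \eqref{OS} we write $U=(u,v,\Theta)$ and $\nabla=(i,\partial_s)$. The $L^2$ norm on an interval is denoted by $\|\cdot\|$.

\begin{theorem}\label{thm-OS}
There is $J_0\ge1$ such that the following holds for each $J\ge J_0$. Let $I$ be a bounded interval of length at least $2$, let $0<\eps\le1$ and $\delta=\eps^{1/3}$, and let $U\in H^2(I)$ solve \eqref{OS}.

(i) If $\operatorname{dist}(0,I)\le\delta$, then
$$
\|U\|+\delta\|\nabla U\|\le C_J\,\delta^{-1}(1+|\log\delta|)\|F\|.
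$$

(ii) If $\eps\ge\eps_0>0$, then $\|\nabla U\|\le C_{J,\eps_0}\|F\|$, wherever $I$ is located.
\end{theorem}

\subsection{Time-periodic solutions}

\begin{theorem}[Stratified Couette flow]\label{thm-B}
There are arbitrarily large $J$ for which the following holds. There exist $\alpha,\omega_0,\nu_0>0$ such that, for every $0<\nu\le\nu_0$, the system \eqref{Bous} has a smooth solution $U^\nu(\omega_\nu t,x,y)$, where $U^\nu$ is admissible, $2\pi$-periodic in $\tau$ and $2\pi/\alpha$-periodic in $x$. As $\nu\to0$,
$$
\omega_\nu\to\omega_0,\qquad \nu^{-1/2}U^\nu\to U_*\quad\text{in }L^\infty_\tau(H^1\cap L^\infty).
$$
The limit $U_*$ is a sum of four inviscid travelling waves with nonzero frequencies, and $U_*(\tau)\ne0$ for every $\tau$.
\end{theorem}

Our main result follows from Theorem \ref{thm-B} and \eqref{lift}.

\begin{theorem}[Keplerian flow]\label{thm-K}
Let $f(f-1)>0$; for instance, let $f=4/3$. There exist $L_1,L_3,\nu_0,C>0$ such that, for every $0<\nu\le\nu_0$, the problem \eqref{NS}--\eqref{BC} has a smooth solution $\bv=ye_1+\bw^\nu$ with the following properties. The perturbation $\bw^\nu$ and the pressure have periods $L_1$ in $x_1$ and $L_3$ in $x_3$. The perturbation has zero mean, is periodic and non-constant in time, and satisfies
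$$
\|\bw^\nu(t)\|_{L^2}\ge C^{-1}\nu^{1/2},\qquad\|\bw^\nu(t)\|_{H^1\cap L^\infty}\le C\nu^{1/2}\qquad\text{for all }t.
$$
In particular, the laminar flow is not globally attracting, and its basin of attraction contains no $H^1$ ball about it of radius $2C\nu^{1/2}$.
\end{theorem}

\begin{remark}
These solutions are subcritical within the oblique class. By Theorem \ref{thm-OS}(ii) and the energy inequality, the linearization of \eqref{Bous} has no imaginary eigenvalue for any wave number $k\ge1$ and any $\nu>0$. It is stable for large $\nu$, and hence for all $\nu$. For comparison, Zhai and Zhao \cite{ZZ} proved stability of the stratified flow without walls under Sobolev perturbations smaller than a constant times $\nu^{1/2}$.
\end{remark}

\begin{remark}
By the energy identity, the time average of $-\int w_1^\nu w_2^\nu$ is positive and of order $\nu^2$. In the language of discs, angular momentum is carried outwards, but very weakly. We make no claim about turbulence or about the stability of the periodic orbits. The spatial periods are specially chosen. No-slip walls, which damp the neutral waves at the larger rate $\nu^{1/2}$, are not covered.
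\end{remark}

\section{Inviscid solutions near critical layers}

In this section we choose the neutral waves, construct their second-order correction, and determine the signs of $\Gamma$ and $G$.

\subsection{Two resonant waves}

\begin{lemma}\label{lem-res}
Let $J_1\ge1$. There are a sequence of integers $M\to\infty$ and convergent sequences $\sigma=\sigma_M\ge1$ and $J=J^{(M)}\ge J_1$ with the following property. For $l\in\{1,2,\dots\}$ and $j\in\{1,2,\dots,\infty\}$, the equation $\cT\psi=0$ has a nonzero solution in $H^1_0(l\sigma,\,l\sigma+2jM\sigma)$ if and only if $(l,j)=(1,1)$ or $(2,2)$. In the second case the solution does not change sign.
\end{lemma}

\begin{proof}
Let $\lambda_1(\sigma,L)<\lambda_2(\sigma,L)<\cdots$ be the Dirichlet eigenvalues of $-\psi''+\psi=\lambda s^{-2}\psi$ on $(\sigma,\sigma+L)$, for $0<L\le\infty$. The spectrum is discrete because $s^{-2}\to0$. By the min-max principle, $\lambda_p$ is continuous on $(0,\infty)\times(0,\infty]$, strictly increasing in $\sigma$, strictly decreasing in $L$, and larger than $\sigma^2$. Test functions supported in $(\sigma,\sigma+\sqrt\sigma)$ show that $\lambda_p(\sigma,\infty)/\sigma^2\to1$ as $\sigma\to\infty$.

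Let $\sigma_0=\sqrt{J_1}$. Choose $p$ such that $\lambda_p(\sigma_0,\infty)>\lambda_1(2\sigma_0,\infty)$, and then $\sigma_1>\sigma_0$ such that $\lambda_p(\sigma_1,\infty)<\lambda_1(2\sigma_1,\infty)$. For large $M$, the intermediate value theorem gives $\sigma\in[\sigma_0,\sigma_1]$ with
$$
J:=\lambda_p(\sigma,2M\sigma)=\lambda_1(2\sigma,4M\sigma).
$$
Along a subsequence, $\sigma\to\sigma_\infty$ and $J\to\lambda_p(\sigma_\infty,\infty)=\lambda_1(2\sigma_\infty,\infty)$.

Let $M$ be large. For $l\ge3$, all eigenvalues are at least $\lambda_1(3\sigma,\infty)>J$. For $l=1,2$, each $\lambda_{p'}(l\sigma,2jM\sigma)$ tends to $\lambda_{p'}(l\sigma_\infty,\infty)$ uniformly in $j$. Hence only $p'=p$ (if $l=1$) or $p'=1$ (if $l=2$) can give the value $J$. Strict monotonicity in $L$ then forces $j=l$.
\end{proof}

We take any $J_1\ge J_0$ and set
$$
\alpha=M\sigma,\qquad c=1+\frac1M,\qquad\omega_0=\alpha c,\qquad d=c-y,\qquad\mu=\sqrt{J-1/4}.
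$$
The integer $M$ will be fixed in Proposition \ref{prop-G}, independently of $\nu$. For a mode $(j,n)$ with $j\ne0$,
\begin{equation}\label{lattice}
|n|\omega_0-|j|\alpha=l\sigma,\qquad l=|n|(M+1)-|j|M\in\mathbb Z.
\end{equation}
The mode has no critical layer in $[-1,1]$ exactly when $l\ge1$. By Lemma \ref{lem-res}, such a mode carries a neutral wave only if $|j|=|n|\in\{1,2\}$. We call these modes \emph{resonant}.

Let $\phi_1(y)$ and $\phi_2(y)\ge0$ be the real profiles of the waves $(1,1)$ and $(2,2)$, normalized by $\int\phi_j^2d^{-3}=1$. For $z_1,z_2\in\CC$, put
\begin{equation}\label{waves}
\psi_+=\Re\sum_{j=1,2}z_j\phi_j(y)e^{ij(\alpha x-\tau)},\qquad\theta_+=-\frac{\psi_+}d,\qquad\zeta_+=\Delta\psi_+=-\frac{J\psi_+}{d^2}.
\end{equation}
Let $U[z_1,z_2]$ be the sum of this right-going field and its mirror image under \eqref{sym}. These fields form a real space $\cK$ of dimension four, and the $R$-even ones are those with real coordinates. They are annihilated by
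$$
L_0U=D_0U+(v,-J\theta,v),\qquad D_0=\omega_0\partial_\tau+y\partial_x.
$$

\subsection{Solvability conditions}

Let $U$ be admissible, with $\theta=0$ on the walls. We define two admissible fields. The field $HU$ has stream function $\psi-y\theta$ and third component $J\theta+y\zeta$. The field $H_2(U)$ has stream function $-\theta^2/2$ and third component $\theta\zeta$. Their sum is the gradient of the classical pseudo-energy \cite{AHMR}, whose conservation takes the following form.

\begin{lemma}\label{lem-H}
If $U$ is smooth and admissible, with $\theta=0$ on the walls, then $\la\cF_\omega(U),HU+H_2(U)\ra=0$ for every $\omega$.
\end{lemma}

\begin{proof}
Put $\varrho=y+\theta$ and $\Psi=y^2/2+\psi$. By \eqref{vort}, the pairing equals
$$
\int(D_U\zeta+J\partial_x\theta)(\varrho^2/2-\Psi)+(J\theta+\varrho\zeta)D_U\varrho.
$$
We have $\int D_U(\zeta\varrho^2/2)=0$, $\int\varrho^2\partial_x\theta=0$ and $-\int\Psi D_U\zeta=\omega\int\zeta\partial_\tau\psi=0$. The two remaining terms are $-J\int\theta v$ and $J\int\theta v$.
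\end{proof}

The quadratic part of this identity reads $\la L_0U,HU\ra=0$. By polarization and density,
\begin{equation}\label{adj}
\la L_0Z,HV\ra=0\qquad\text{for all }V\in\cK\text{ and all admissible }Z.
\end{equation}
For $V\in\cK$, the right-going part of $HV$ has stream function $-c\theta_+$ and third component $c\zeta_+$. Hence
\begin{equation}\label{inner}
\la U[z_1,z_2],HU[z_1',z_2']\ra=2cJ\,\Re(z_1\bar z_1'+z_2\bar z_2').
\end{equation}
We define $\Pi F\in\cK$ by requiring $\la F-\Pi F,HV\ra=0$ for all $V\in\cK$. The projection $\Pi$ commutes with $R$.

\begin{lemma}\label{lem-triad}
Let $q=\frac{3\alpha}4\int\phi_1^2\phi_2d^{-4}>0$. For $U=U[z_1,z_2]\ne0$ and $\omega_1\in\RR$,
\begin{gather}
\Pi(\omega_1\partial_\tau U+\bu\cdot\nabla U)=U\big[-i(\omega_1z_1+q\bar z_1z_2),\,-i(2\omega_1z_2+qz_1^2)\big],\label{triad}\\
\la\nabla U,\nabla HU\ra=4cJ(J+2)\int\theta_+^2d^{-3}>0.\label{damp}
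\end{gather}
\end{lemma}

\begin{proof}
The product of a right-going and a left-going wave has no resonant mode. By symmetry, it is enough to compute with the right-going part and double the result. From \eqref{waves},
$$
\bu_+\cdot\nabla\theta_+=d^{-2}\psi_+\partial_x\psi_+,\qquad\bu_+\cdot\nabla\zeta_+=2Jd^{-3}\psi_+\partial_x\psi_+.
$$
If $V\in\cK$ has right-going stream function $\widetilde\psi_+$, we obtain
$$
\la\bu\cdot\nabla U,HV\ra=-3cJ\int d^{-4}\,\widetilde\psi_+\,\partial_x(\psi_+^2).
$$
With \eqref{inner}, this gives \eqref{triad}.

Since $\zeta_+=0$ on the walls, $\la\nabla U,\nabla HU\ra=4c\int\nabla\zeta_+\cdot\nabla\theta_+$. Using $\zeta_+=J\theta_+/d$, we find
$$
\int\nabla\zeta_+\cdot\nabla\theta_+=J\int\big(|\nabla\theta_+|^2d^{-1}-\theta_+^2d^{-3}\big).
$$
Moreover $\nabla\cdot(d^2\nabla\theta_+)+J\theta_+=0$. Multiplying by $\theta_+d^{-3}$ gives $\int|\nabla\theta_+|^2d^{-1}=(J+3)\int\theta_+^2d^{-3}$, and \eqref{damp} follows.
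\end{proof}

For real parameters $b$ and $\omega_1$, we set
\begin{equation}\label{defs}
\begin{gathered}
U_1=U[1,b],\qquad S=\omega_1\partial_\tau U_1+\bu_1\cdot\nabla U_1,\\
BZ=\omega_1\partial_\tau Z+\bu_1\cdot\nabla Z+\bz\cdot\nabla U_1,
\end{gathered}
\end{equation}
where $\bz$ is the velocity of $Z$. The field $U_1$ is $R$-even and $S$ is $R$-odd. By \eqref{triad}, $\Pi S=0$ at
\begin{equation}\label{lock}
b=1/\sqrt2,\qquad\omega_1=-q/\sqrt2.
\end{equation}
This zero is nondegenerate, since the Jacobian of $(\omega_1+qb,\,2\omega_1b+q)$ with respect to $(b,\omega_1)$ equals $2\sqrt2\,q$ there.

\subsection{The inhomogeneous Taylor--Goldstein equation}

Consider a mode with wave number $k>0$ and speed $c_*$. Suppose that the curl of the velocity of $F$ and the third component of $F$ have the coefficients $-ikf_1$ and $-ikf_2$ on this mode. Then $L_0U+F=0$ becomes
\begin{equation}\label{forced}
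(y-c_*)\zeta+J\theta=f_1,\qquad(y-c_*)\theta-\psi=f_2,\qquad\psi(\pm1)=0,
\end{equation}
with $\zeta=(\partial_y^2-k^2)\psi$. The functions $f_1,f_2$ are real when $F$ is $R$-odd. In the variable $s=k(y-c_*)$,
\begin{equation}\label{def-h}
\cT\psi=h:=sf_1/k-Jf_2.
\end{equation}

Assume now that $|c_*|<1$. The homogeneous equation has a basis of the form $s^{1/2\pm i\mu}$ times even entire functions. We continue these solutions from $s>0$ to $s<0$ through the lower half-plane, and regard them as boundary values from that half-plane. Lemma \ref{lem-smooth} will show that viscosity selects this branch.

Let $\varphi_\pm$ be a nonzero homogeneous solution that vanishes at $y=\pm1$ and is real for $\pm s>0$. The Wronskian $w=\varphi_-\varphi_+'-\varphi_-'\varphi_+$ is not zero. Indeed, on a half-axis where a solution is a multiple of a real one, its coefficients of $|s|^{1/2\pm i\mu}$ have equal moduli. Crossing $s=0$ multiplies the ratio of these moduli by $e^{\pm2\pi\mu}$.

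On $\pm s>0$, the solution $\Im(\varphi_\mp/w)$ has zero Wronskian with $\varphi_\pm$. Hence it equals $\kappa_\pm\varphi_\pm$ for a real constant $\kappa_\pm$. Finally, we put
$$
\ell_\pm=\operatorname{f.p.}\int_{\pm s>0}s^{-2}\varphi_\pm h\,ds,
$$
where the integrals end at the walls. Hadamard's finite part is defined here by analytic continuation in the exponents, which are not integers. Integration by parts therefore produces no term at $s=0$, and $\ell_\pm=0$ if $h=\cT g$ with $g\in C_c^\infty$.

\begin{lemma}\label{lem-flux}
Let $|c_*|<1$, and let $f_1,f_2$ be real and analytic. Then \eqref{forced} has a unique solution which, near $c_*$, is the sum of an analytic solution and the boundary value of a homogeneous one. The number $P=\int(f_1\theta+f_2\zeta)\,dy$ satisfies
\begin{equation}\label{flux}
\Im P=k\big(\kappa_+\ell_+^2+\kappa_-\ell_-^2+2\Im(1/w)\,\ell_+\ell_-\big).
\end{equation}
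\end{lemma}

\begin{proof}
Uniqueness follows from $w\ne0$ and the absence of nonzero analytic homogeneous solutions.

Suppose first that $f_1,f_2$ vanish near $c_*$. Then
$$
\psi(s)=\frac1w\int\varphi_-(\min(s,s'))\,\varphi_+(\max(s,s'))\,\frac{h(s')}{s'^2}\,ds',
$$
and $\theta=(\psi+f_2)/(y-c_*-i0)$. Up to a real number, $P=k\int s^{-2}h\psi\,ds$. The imaginary part of the Green function is $\kappa_\pm\varphi_\pm(s)\varphi_\pm(s')$ when $\pm s,\pm s'>0$. It is $\Im(1/w)\varphi_-(s)\varphi_+(s')$ when $s<0<s'$. This gives \eqref{flux}.

In general, since $n(n-1)+J\neq0$ for every integer $n$, the Frobenius method gives a real analytic solution $\psi_r$ of \eqref{def-h} near $s=0$. It satisfies $\psi_r=-f_2$ at $c_*$, so $\theta_r=(\psi_r+f_2)/(y-c_*)$ is analytic too. We subtract a cutoff of $(\psi_r,\theta_r)$, which reduces the problem to the first case and does not change $\ell_\pm$. It does not change $\Im P$ either, because the operator in \eqref{forced} is real and symmetric for the bilinear pairing that defines $P$.
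\end{proof}

We can now construct an admissible second-order correction $U_2$, with no mode $(0,0)$, such that
\begin{equation}\label{U2}
L_0U_2+(1-\Pi)S=0,\qquad\Pi U_2=0.
\end{equation}
The mode $(0,0)$ of $S$ vanishes against admissible fields, by parity. Up to the signs of $j$ and $n$, the other modes of $S$ fall into two groups.

The modes $(1,1)$, $(2,2)$, $(3,3)$, $(4,4)$, $(1,3)$, $(0,2)$ and $(0,4)$ have no critical layer. On these, \eqref{U2} has a unique smooth solution, which is $R$-even. This is immediate for $j=0$. For $j\neq0$ it follows from Lemma \ref{lem-res}, \eqref{adj} and the Fredholm alternative.

The modes $(2,0)$, $(4,0)$ and $(3,1)$ have an interior critical layer, and on these we use Lemma \ref{lem-flux}.

The symmetry \eqref{sym} follows from uniqueness. The third component of $S$ vanishes on the walls, and so does that of $U_2$. Also, $U_2$ depends polynomially on $(b,\omega_1)$.

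\subsection{The sign of the energy transfer}

\begin{proposition}\label{prop-G}
Let $(b,\omega_1)$ be given by \eqref{lock}. If $M$ is large enough, then
$$
G:=-\la BU_2,HU_1\ra>0.
$$
\end{proposition}

We use the real solutions
$$
\varphi_{\rm d}=\sqrt{2s/\pi}\,K_{i\mu}(s)\sim e^{-s},\qquad\varphi_{\rm g}=\sqrt{2\pi s}\,\Re I_{i\mu}(s)\sim e^s
$$
of \eqref{TG} on $s>0$. These asymptotics as $s\to\infty$ may be differentiated, and they are locally uniform in $\mu$. The sign of $G$ comes from the following fact.

\begin{lemma}\label{lem-ell}
For $t<1$, let $\ell(t)=\operatorname{f.p.}\int_0^\infty s^{-2}\varphi_{\rm d}(s)e^{ts}\,ds$. Then $\ell^2$ is strictly increasing on $(-1,1)$.
\end{lemma}

\begin{proof}
The function $\ell$ is real and analytic. It is not identically zero, being the Laplace transform of a nonzero distribution. Integrating $\varphi_{\rm d}''-\varphi_{\rm d}+Js^{-2}\varphi_{\rm d}=0$ against $e^{ts}$ gives $(1-t^2)\ell''=J\ell$. Thus $\ell(-1)=0$, and on $(-1,1)$
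$$
(\ell^2)''=2\ell'^2+\frac{2J\ell^2}{1-t^2}>0.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-G}]
{\bf Reduction to one mode.} Let $V$ be smooth and admissible, with third component zero on the walls. We apply Lemma \ref{lem-H} to $AU_1+A^2V$ with $\omega=\omega_0+A\omega_1$. The coefficient of $A^4$ gives
$$
\la BV,HU_1\ra+\la S,HV\ra+\la L_0V+S,H_2(U_1)\ra=0,
$$
where we used $\la L_0V,HV\ra=0$. This relation is affine in $V$. By mollifying near the critical layers, it extends to $V=U_2$. Since $\Pi S=0$, we obtain $G=\la S,HU_2\ra$.

The modes without a critical layer contribute nothing, by parity. On the other modes, \eqref{forced} gives $y\theta-\psi=c_*\theta+f_2$ and $J\theta+y\zeta=c_*\zeta+f_1$. Such a mode and its complex conjugate therefore contribute $-2kc_*\Im P$. This vanishes for $(2,0)$ and $(4,0)$. The mode $(3,1)$ and its mirror image contribute equally. Hence
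\begin{equation}\label{GP}
G=-4\omega_0\Im P,\qquad\text{with }k=3\alpha,\quad c_*=c/3.
\end{equation}

\medskip\noindent{\bf The source as $M\to\infty$.} The mode $(3,1)$ of $S$ comes from the waves with stream functions $\frac b2\phi_2e^{2i(\alpha x-\tau)}$ and $\frac12\check\phi_1e^{i(\alpha x+\tau)}$, where $\check\phi_1(y)=\phi_1(-y)$. A direct computation shows that $f_1$ and $f_2$ are both given by
\begin{equation}\label{source}
-\frac b{12}\Big[(g_--g_+)(\phi_2'\check\phi_1-2\phi_2\check\phi_1')-(2g_-'+g_+')\phi_2\check\phi_1\Big].
\end{equation}
Here $g_\pm=-J(y\mp c)^{-2}$ for $f_1$, and $g_\pm=(y\mp c)^{-1}$ for $f_2$.

For large $L$, let $\varphi^L=\varphi_{\rm d}-\varphi_{\rm g}\,\varphi_{\rm d}(L)/\varphi_{\rm g}(L)$, which vanishes at $L$. On $[1,L]$ we have $|\varphi^L|+|\partial_s\varphi^L|\le Ce^{-s}$. Also $e^s\partial_s^n\varphi^L\to(-1)^n$ when $s$ and $L-s$ tend to infinity. Up to constant factors, which we drop,
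$$
\phi_j(y)=\varphi^{j\alpha(c+1)}\big(j\alpha(c-y)\big).
$$

Let $s=3\alpha(y-c/3)$. For bounded $s$, the product $\phi_2\check\phi_1$ is asymptotic to $e^{-8\alpha c/3}e^{s/3}$, and $\phi_2'\check\phi_1-2\phi_2\check\phi_1'$ is asymptotic to $4\alpha$ times this. For $f_2$, the factor $g_--g_+$ tends to $9/4$. The term $sf_1/k$ in \eqref{def-h} is smaller than $f_2$ by a factor $O(1/\alpha)$. Consequently $h(0)\ne0$, and
\begin{equation}\label{hlim}
h(s)/h(0)\to e^{s/3}\quad\text{in }C^\infty_{\rm loc}(\RR).
\end{equation}
If $|y-c/3|\le1/3$, then $(c\mp y)^{-1}$ is bounded. Otherwise $|s|\ge\alpha$, and $(c\mp y)^{-1}\le M\le|s|$. So \eqref{source} also gives, across the whole channel,
\begin{equation}\label{hdom}
|h(s)/h(0)|\le C(1+|s|)^4e^{s/3}.
\end{equation}

\medskip\noindent{\bf The Green function as $M\to\infty$.} The walls lie at points $s_\pm\to\pm\infty$. We take $\varphi_\pm(s)=\varphi^{|s_\pm|}(|s|)$ for $\pm s>0$. Below, $\mu$, $\varphi_{\rm d}$, $\varphi_{\rm g}$ and $\ell$ refer to the limit of $J$. The classical formulas
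$$
K_{i\mu}(e^{i\pi}s)=e^{\pi\mu}K_{i\mu}(s)-i\pi I_{i\mu}(s),\qquad\pi\Im I_{i\mu}(s)=-\sinh(\pi\mu)K_{i\mu}(s)
$$
(see \cite[Sections 10.27 and 10.34]{NIST}) show that, for $s>0$,
$$
\varphi_-(s)\to\varphi_{\rm g}(s)+i\cosh(\pi\mu)\varphi_{\rm d}(s),\qquad\varphi_+(-s)\to\varphi_{\rm g}(s)-i\cosh(\pi\mu)\varphi_{\rm d}(s).
$$
Hence $w\to-2$ and $\kappa_\pm\to\mp\frac12\cosh(\pi\mu)$. By \eqref{hlim}, \eqref{hdom} and dominated convergence, $\ell_\pm/h(0)\to\ell(\pm1/3)$. Now \eqref{flux} and \eqref{GP} yield
$$
\frac G{6\alpha\omega_0h(0)^2}\ \longrightarrow\ \cosh(\pi\mu)\big(\ell(1/3)^2-\ell(-1/3)^2\big),
$$
which is positive by Lemma \ref{lem-ell}.
\end{proof}

We fix such an $M$, and with it $J$, $\sigma$, $\alpha$, $c$ and $\omega_0$.

\section{The Airy operator}

\subsection{A resolvent bound}

We recall a standard estimate, together with its proof.

\begin{lemma}\label{lem-Airy}
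If $g\in H^1_0(I)$ and $\cA g=g_0+g_1'$, then $\|g\|\le C(\delta^{-1}\|g_0\|+\delta^{-2}\|g_1\|)$.
\end{lemma}

\begin{proof}
Let $n=\|g\|+\delta\|g'\|$ and $r=\|g_0\|+\delta^{-1}\|g_1\|$. Testing with $g$ and taking the real part gives $\delta^3\|g'\|^2\le rn$. Testing with $\tanh(s/\delta)g$ and taking the imaginary part gives
$$
\int s\tanh(s/\delta)|g|^2\le Crn+\delta^2\|g'\|\|g\|.
$$
Since $\delta\|g\|^2\le C\big(\delta^3\|g'\|^2+\int s\tanh(s/\delta)|g|^2\big)$, we obtain $\delta n^2\le Crn$.
\end{proof}

\subsection{Function spaces}

Write $\Lambda=|\log\nu|$. We let $\omega=\omega_0+O(\nu^{1/2})$ and define
$$
\la L_\nu U,\Phi\ra=\la L_0U+(\omega-\omega_0)\partial_\tau U,\Phi\ra+\nu\la\nabla U,\nabla\Phi\ra.
$$
On the mode $(j,n)$ we have $\nabla=(ij\alpha,\partial_y)$. We use the norms
$$
|U|_0=\sum_{j,n}\|U_{jn}\|,\qquad|F|_*=\sum_{j,n}\ \sup_{\Phi\in H^1(-1,1)^3}\frac{|\la F_{jn},\Phi\ra|}{\|\Phi\|+\nu^{1/2}\|\nabla\Phi\|},
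$$
$$
\|U\|_\nu=|U|_0+\nu^{1/3}|\nabla U|_0+|D_0U|_*.
$$
In bounding a source term by $|\cdot|_*$, we may replace it by any functional that agrees with it on admissible fields. Multiplication by a smooth periodic function is bounded in all three norms, uniformly in $\nu$. The one-dimensional Sobolev inequality gives
\begin{equation}\label{Sob}
\sum_{j,n}\|U_{jn}\|_{L^\infty}\le C\nu^{-1/6}\|U\|_\nu,\qquad|\bu\cdot\nabla V|_0\le C\nu^{-1/2}\|U\|_\nu\|V\|_\nu.
\end{equation}

\subsection{Smoothing of the inviscid singularity}

\begin{lemma}\label{lem-smooth}
There is a smooth admissible field $U_2^\nu$, with the same modes as $U_2$ and with $\Pi U_2^\nu=0$, such that
$$
\|U_2^\nu\|_\nu\le C\Lambda^{1/2},\qquad|L_\nu U_2^\nu+(1-\Pi)S|_*\le C\nu^{1/2}\Lambda^{1/2}.
$$
Moreover $\la U_2^\nu,\Psi\ra\to\la U_2,\Psi\ra$ for every smooth $\Psi$. These statements are uniform for bounded $(b,\omega_1)$.
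\end{lemma}

\begin{proof}
A fixed smooth field $V$ satisfies $|(L_\nu-L_0)V|_*\le C\nu^{1/2}$, so we keep the smooth part of $U_2$ unchanged.

Consider a critical mode, with wave number $k>0$ and speed $c_*$. We multiply its stream function and third component by a cutoff that is supported in $(-1,1)$ and equals one near $c_*$, and we call the result $(\psi,\theta)$. The operator in \eqref{forced} maps this pair to smooth functions with compact support. Let $\eta$ be the Fourier variable dual to $y$. The singularities are of the form $(y-c_*-i0)^{1/2\pm i\mu}$ for $\psi$ and $(y-c_*-i0)^{-1/2\pm i\mu}$ for $\theta$, with smooth coefficients. Hence
$$
(1+|\eta|)|\hat\psi|+|\hat\theta|\le C(1+|\eta|)^{-1/2},
$$
and both transforms decay rapidly as $\eta\to+\infty$.

Choose a real Schwartz function $\mathsf a$ with $\mathsf a(\xi)=e^{\xi^3/3}$ for $\xi\le1$. Put $\rho=(\nu/k)^{1/3}$, and let $\mathsf A$ be the Fourier multiplier $\mathsf a(\rho\eta)$. Then
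$$
\big(ik(y-c_*)-\nu\partial_y^2\big)\mathsf A-\mathsf A\,ik(y-c_*)
$$
is the multiplier $k\rho\,(\xi^2\mathsf a-\mathsf a')|_{\xi=\rho\eta}$. It is supported in $\eta\ge1/\rho$, so it maps $\zeta$ and $\theta$ to functions that are smaller than any power of $\nu$. All other terms in the equations for $\zeta$ and $\theta$ commute with $\mathsf A$. Also, $\mathsf A-1$ is $O(\nu)$ on a fixed Schwartz function.

We replace $(\psi,\theta)$ by $(\mathsf A\psi,\mathsf A\theta)$, and cut off the tails near the walls, which are again smaller than any power of $\nu$. The resulting field is $O(\Lambda^{1/2})$ in $L^2$, and its gradient is $O(\nu^{-1/3})$ in $L^2$. The remaining errors come from $(\omega-\omega_0)\partial_\tau$ and $\nu k^2$, and they are $O(\nu^{1/2}\Lambda^{1/2})$ in $L^2$. Symmetric cutoffs preserve \eqref{sym}. The convergence follows from $\mathsf a(0)=1$.
\end{proof}

\section{Orr--Sommerfeld solutions near critical layers}

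We first prove Theorem \ref{thm-OS}, and then invert $L_\nu$ away from $\cK$.

\subsection{Energy estimates}

Let $U$ solve \eqref{OS}. We note that $|\nabla v|=|(u,v)|$ and $|\nabla U|\ge|U|$. The vorticity $\zeta=u'-iv=i\Delta v$ vanishes on $\partial I$, satisfies $\|\zeta\|=\|\nabla(u,v)\|$, and solves
\begin{equation}\label{zeta}
\cA\zeta+iN\Theta=F_1'-iF_2.
\end{equation}
For a real weight $\eta(s)$, we test \eqref{OS} with $\Phi_\eta=\eta U+(i\eta'v,0,0)$, whose velocity is divergence free. This gives
\begin{equation}\label{mult}
\begin{aligned}
&i\int\big(s\eta|U|^2-\eta'|v|^2+2N\eta\Im(v\bar\Theta)\big)+\int(s\eta'u\bar v+\eta v\bar u)\\
&\qquad+\eps\la\nabla U,\nabla\Phi_\eta\ra=\la F,\Phi_\eta\ra.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem-far}
There are $C$ and $R_0\ge4$, depending only on $J$, such that
\begin{gather}
\eps\|\nabla U\|^2\le\tfrac12\|U\|^2+\|F\|\|U\|,\label{en}\\
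\||s|^{1/2}U\|+\|\nabla p\|\le C(\|U\|+\|F\|),\label{tight}\\
\|U\|\le C\big(\|U\|_{L^2(|s|\le R_0)}+\|F\|\big),\label{far}\\
\|\nabla U\|\le C(\delta^{-1}\|U\|+\delta^{-2}\|F\|)\qquad\text{if }\eps\le1.\label{grad}
\end{gather}
\end{lemma}

\begin{proof}
The real part of \eqref{mult} with $\eta=1$ gives \eqref{en}. The imaginary part with $\eta=\tanh s$, together with \eqref{en}, bounds $\||s|^{1/2}U\|$. That bound implies \eqref{far}.

For the pressure, we test the momentum equations with $\nabla p$. The viscous term vanishes, because $\Delta(u,v)=(\zeta',-i\zeta)$ and $\zeta=0$ on $\partial I$. The term $is(u,v)$ contributes $-i\int v\bar p$. This completes \eqref{tight}.

Finally, \eqref{grad} follows from Lemma \ref{lem-Airy}, applied to \eqref{zeta} and to $\cA\Theta'=-i\Theta-Nv'+F_3'$.
\end{proof}

\subsection{Inside the critical layer}

Let $\eps\le1$. Fix a smooth function $m_0\ge1$ with $m_0(s)=|s|$ for $|s|\ge2$, and put $m(s)=\delta m_0(s/\delta)\approx\delta+|s|$. We define
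$$
\cE_1=\|m^{-1/2}\nabla U\|,\qquad\cE_0=\|m^{-3/2}U\|+\|m^{-5/2}v\|,
$$
$$
\cD=\delta^{3/2}(\cE_0+\cE_1)+\delta^{-1}\|F\|,\qquad\cU=\|U\|+\|v/m\|.
$$
The next lemma is the only place where $J$ has to be large. The weight $1/m$ is suggested by the wave action, which is the energy divided by the intrinsic frequency.

\begin{lemma}\label{lem-action}
There is $J_0$ such that, for $J\ge J_0$,
$$
\cD^2\le C\big(\delta^{-2}\|F\|^2+\delta^{-1}\|F\|\,\cU\big).
$$
\end{lemma}

\begin{proof}
In this proof $C$ is an absolute constant. The real part of \eqref{mult} reads
$$
\int(s\eta)'\Re(u\bar v)+\eps\Re\la\nabla U,\nabla\Phi_\eta\ra=\Re\la F,\Phi_\eta\ra,
$$
and does not involve $N$. Take $\eta=1/m$. Then $(s\eta)'$ is supported in $|s|\le2\delta$ and is $O(\delta^{-1})$. Also $|\nabla\Phi_\eta-\eta\nabla U|\le C(m^{-2}|U|+m^{-3}|v|)$. Therefore
\begin{equation}\label{act1}
\eps\cE_1^2\le C\eps\cE_0^2+C\delta^{-1}\|F\|\,\cU.
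\end{equation}
It suffices to show that, for each $r\in(0,1)$ and all $N\ge N(r)$,
\begin{equation}\label{act2}
\cE_0\le Cr\big(\cE_1+\delta^{-5/2}\|F\|\big).
\end{equation}
Indeed, we can then fix $r$ small and absorb $\cE_0$ in \eqref{act1}.

The region $m\ge1/r$ contributes at most $2r\cE_1$ to $\cE_0$. We cover the rest of $I$ by disjoint intervals $I'\subset I$ of length $L\approx\min(m,1)$. On such an interval, $\delta\le CL$, $L\le Cm$ and $|s|\le CL/r$. We rescale $I'$ to $(0,1)$ and put $\tilde v=v/L$. The third equation in \eqref{OS} and \eqref{zeta} give, with norms taken on $(0,1)$,
$$
N\|(\tilde v,\Theta)\|_{H^{-2}}\le Cr^{-1}\big(\|\tilde v\|_{H^2}+\|\Theta\|_{H^1}+L^{-1}\|F\|\big).
$$
By compactness of the Sobolev embeddings,
$$
\|\tilde v\|_{H^1}+\|\Theta\|\le r\big(\|\tilde v\|_{H^2}+\|\Theta\|_{H^1}\big)+C_r\|(\tilde v,\Theta)\|_{H^{-2}}.
$$
We may assume that $r$ is small. For $N\ge N(r)$, we combine the two inequalities and scale back:
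$$
\|U\|_{L^2(I')}+L^{-1}\|v\|_{L^2(I')}\le Cr\big(L\|\nabla U\|_{L^2(I')}+L^{-1}\|F\|_{L^2(I')}\big).
$$
Multiplying by $m^{-3/2}$ and summing the squares proves \eqref{act2}.
\end{proof}

\subsection{The slow part}

Outside the layer, $v$ and $p$ are propagated by the inviscid equation.

\begin{lemma}\label{lem-slow}
If $\eps\le1$ and $\operatorname{dist}(0,I)\le\delta$, then $\cU\le C_J(1+|\log\delta|)^{1/2}\cD$.
\end{lemma}

\begin{proof}
With norms taken on $I\cap\{|s|\le4\delta\}$, the definition of $\cD$ gives
\begin{equation}\label{layer}
\|U\|+\delta\|\nabla U\|+\delta^{-1}\|v\|\le C\cD.
\end{equation}
We next treat $I\cap\{s>3\delta\}$; the other side is similar. If this set is not empty, then $[2\delta,3\delta]\subset I$.

For $2\delta\le s\le R_0+1$, the system \eqref{OS} implies
$$
\begin{aligned}
sv'&=v+ip-\eps u''+O(\eps|\nabla U|+|F|),\\
s(ip)'&=(s^2-J)v+\eps N\Theta''+O(\eps|\nabla U|+|F|).
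\end{aligned}
$$
Thus $\mathbf y=(v,ip)-\eps s^{-1}(-u',N\Theta')$ solves
\begin{equation}\label{slowODE}
s\mathbf y'=\begin{pmatrix}1&1\\ s^2-J&0\end{pmatrix}\mathbf y+O\big(\eps s^{-1}|\nabla U|+|F|\big).
\end{equation}
At $s=0$ the matrix has the distinct eigenvalues $\frac12\pm i\mu$. By Gronwall's inequality, the propagator from $s'$ to $s\ge s'$ is $O((s/s')^{1/2})$.

We need an initial value. By \eqref{layer} and the second equation in \eqref{OS}, $\|p'\|_{L^2(2\delta,3\delta)}\le C\cD$. We integrate the first equation against a bump of unit mass on $(2\delta,3\delta)$, and integrate the viscous term by parts. This bounds an average of $p$ by $C\delta^{1/2}\cD$. Hence $\|\mathbf y\|_{L^2(2\delta,3\delta)}\le C\delta\cD$, and $|\mathbf y(s_1)|\le C\delta^{1/2}\cD$ at some $s_1\in(2\delta,3\delta)$.

Duhamel's formula for \eqref{slowODE} and the Cauchy--Schwarz inequality now give
$$
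s^{-1/2}|\mathbf y(s)|\le C\cD+C\int_{2\delta}^s\big(\eps t^{-5/2}|\nabla U|+t^{-3/2}|F|\big)\,dt\le C\cD.
$$
It follows that
\begin{equation}\label{vp}
\|(v,p)/s\|_{L^2(3\delta\le|s|\le R_0+1)}\le C(1+|\log\delta|)^{1/2}\cD.
\end{equation}

Let $\chi\ge0$ be a cutoff supported in $3\delta\le|s|\le R_0+1$, equal to one on $4\delta\le|s|\le R_0$, with $|\chi'|\le C/|s|$. We test the first and third equations of \eqref{OS} with $\chi u/s$ and $\chi\Theta/s$. The viscous terms are $O(\cD^2)$, so \eqref{vp} gives
$$
\int\chi(|u|^2+|\Theta|^2)\le C(1+|\log\delta|)^{1/2}\cD\|U\|+C\cD^2.
$$
Combining this with \eqref{layer}, \eqref{vp} and \eqref{far} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-OS}]
In case (i), Lemmas \ref{lem-action} and \ref{lem-slow} give $\cU\le C(1+|\log\delta|)\delta^{-1}\|F\|$. In case (ii), \eqref{far} gives $\cU\le C\cD$, and then Lemma \ref{lem-action} gives $\cU\le C\|F\|$. In both cases the gradient is bounded by \eqref{grad}.
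\end{proof}

\subsection{The exact solver for the periodic problem}

Let $Q$ be the projection obtained by applying $1-\Pi$ and removing the mode $(0,0)$.

\begin{proposition}\label{prop-solver}
Let $|\omega-\omega_0|\le C_1\nu^{1/2}$, with $\nu$ small depending on $C_1$. For each real $F$ with the symmetry \eqref{sym} and $|F|_*<\infty$, there is a unique admissible $W=\cG F$ such that $\|W\|_\nu<\infty$, $QW=W$ and $Q(L_\nu W-F)=0$. It satisfies
$$
\|\cG F\|_\nu\le C\nu^{-1/3}\Lambda\,|F|_*.
$$
If $F$ has only resonant modes, then $\|\cG F\|_\nu\le C\nu^{-1/6}|F|_*$.
\end{proposition}

\begin{proof}
We work mode by mode. Each problem is Fredholm of index zero, so a priori estimates suffice. For $j=0$ and $n\ne0$ we have $v=0$, and $u,\theta$ solve heat equations at the frequency $n\omega$. The estimates are then immediate. Let $j\ge1$, $k=j\alpha$, $\eps=\nu k^2$ and $s=ky-n\omega$.

\medskip\noindent{\bf Sources in $L^2$.} If $\eps\ge1$, then \eqref{en} gives $\eps\|\nabla U\|\le2\|F\|$. Theorem \ref{thm-OS} covers the case $\eps_0\le\eps\le1$ and the case $\operatorname{dist}(0,I)\le\delta\le1$. In the remaining case, we claim that for $\eps_0$ small
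\begin{equation}\label{nonres}
\|U\|\le C\|F\|,
\end{equation}
provided that $\Pi U=0$ if the mode is resonant.

By \eqref{far}, we may assume that $\delta<\operatorname{dist}(0,I)\le R_0$. Then $|n|\le Cj$, so $|n||\omega-\omega_0|\le C\eps^{1/2}<\delta$. By \eqref{lattice},
$$
\operatorname{dist}(0,I)=l\sigma+O(\eps^{1/2}),\qquad1\le l\le C.
$$
Suppose that \eqref{nonres} fails. Then there is a sequence with $\eps\to0$, $\|U\|=1$ and $\|F\|\to0$. We may assume that $l$ and the sign of $n$ are constant, and that $j$ is constant or tends to infinity. By \eqref{tight}, $v$ and $p$ are bounded in $H^1$, and $U$ is uniformly small in $L^2$ for large $|s|$.

Any weak limit solves the homogeneous inviscid system. Its component $v$ solves $\cT v=0$ in $H^1_0$ of one of the intervals of Lemma \ref{lem-res}, up to reflection. That lemma, and the condition $\Pi U=0$ in the resonant case, show that the limit is zero. Hence $v,p\to0$ locally uniformly. Testing the first and third equations of \eqref{OS} with $u$ and $\Theta$, we obtain
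$$
\Big|\int s(|u|^2+|\Theta|^2)\Big|\le C\int(|v|+|p|+|F|)|U|\to0.
$$
Since $s$ has one sign and $|s|\ge1/2$ on $I$, this contradicts $\|U\|=1$. Thus \eqref{nonres} holds, and \eqref{grad} bounds the gradient.

On a resonant mode, the equation reads $L_\nu W=QF+\Pi L_\nu W$. By \eqref{adj}, the last term has norm at most $C(\nu^{1/2}\|W\|+\nu\|\nabla W\|)$. It is absorbed by means of \eqref{nonres} and \eqref{en}.

Returning to the variable $y$ multiplies gradients by $k$. Since $k\eps^{-2/3}\le\nu^{-2/3}$, we obtain in all cases
\begin{equation}\label{L2est}
\|W\|+\nu^{1/3}\|\nabla W\|\le C\nu^{-1/3}\Lambda\|F\|.
\end{equation}
On the resonant modes we have $\|W\|+\nu^{1/2}\|\nabla W\|\le C\|F\|$.

\medskip\noindent{\bf General sources.} Let $\lambda=J+2$. The Lax--Milgram theorem solves $(L_\nu+\lambda)W^0=F$, with $|W^0|_0+\nu^{1/2}|\nabla W^0|_0\le C|F|_*$. We set $W=QW^0+\cG(\lambda W^0)$. This solves the problem up to the error $QL_\nu\Pi W^0$. The error has only resonant modes and has size $O(\nu^{1/2}|F|_*)$, so it is removed by iteration. We obtain both stated bounds for $|W|_0+\nu^{1/3}|\nabla W|_0$.

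\medskip\noindent{\bf The transport term.} Let $D=\omega\partial_\tau+y\partial_x$. The equation bounds $DW$ against test fields that are divergence free and tangent to the walls. The Leray projection is bounded in $L^2$ and in $H^1$, uniformly in $j$. For the gradient part of a test field we have $\la D\bw,\nabla g\ra=\la w_2,\partial_xg\ra$, where $\bw$ is the velocity of $W$. This bounds $|DW|_*$. Finally,
$$
|(D-D_0)W|_*\le C\nu^{1/2}\big(|DW|_*+|\nabla W|_0\big).\qedhere
$$
\end{proof}

\section{Time-periodic solutions for Navier--Stokes}

We perform a Lyapunov--Schmidt reduction with four real parameters $(a,b,\omega_1,\beta)$. They range over a fixed compact set on which $a>0$, and all estimates are uniform on this set. We put
$$
A=a\nu^{1/2},\qquad\omega=\omega_0+A\omega_1,\qquad E=U[0,i],
$$
and define $U_1$, $S$ and $B$ by \eqref{defs}. The mode $(0,0)$ of a field $Z$ is denoted by $Z^0$, and $Z^{\ne}=Z-Z^0$. A coefficient written $O(A^n)$ is smooth and obeys this bound together with all its derivatives.

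\subsection{Coordinates moving with the waves}

The transport term $A\bu_1\cdot\nabla$ is too large to be treated by Proposition \ref{prop-solver}. We remove it by following the displacement of the fluid, in the spirit of the Lagrangian mean theory of Andrews and McIntyre \cite{AM}.

Let $\xi$ be the vector field with stream function $\partial_x^{-1}\theta_1$. It is tangent to the walls. Since $D_0\theta_1=\partial_x\psi_1$, it satisfies
\begin{equation}\label{xi}
\xi_2=-\theta_1,\qquad D_0\xi=\bu_1+\xi_2e_1.
\end{equation}
For each $\tau$, let $X=X_\tau$ be the flow at time $A$ of $\xi(\tau,\cdot)$. It preserves area and the walls, and $X=\mathrm{id}+A\xi+O(A^2)$. For $Z=(\bz,\theta)$, define
$$
TZ=\big((\nabla X)\bz,\ \theta\big)\circ X^{-1}.
$$
Thus $(TZ)\circ X=\mathsf PZ$, where $\mathsf P=1+O(A)$ is a matrix. The map $T$ is a bijection of smooth admissible fields, and it commutes with $R$.

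Let $D_A=\omega\partial_\tau+(ye_1+A\bu_1)\cdot\nabla$. In the new coordinates the transporting velocity is
$$
(\nabla X)^{-1}\big[(ye_1+A\bu_1)\circ X-\omega\partial_\tau X\big]=ye_1+A(\bu_1+\xi_2e_1-D_0\xi)+O(A^2).
$$
By \eqref{xi}, for every scalar $g$,
\begin{equation}\label{straight}
[D_A(g\circ X^{-1})]\circ X=\big(\omega\partial_\tau+y\partial_x+O(A^2)\cdot\nabla\big)g.
\end{equation}

We look for $U=AU_1+TZ$, and define $\cN(Z)$ by
$$
\la\cN(Z),\Phi\ra=\la\cF_\omega(U),T\Phi\ra+\nu\la\nabla U,\nabla T\Phi\ra.
$$
The equation $\cN(Z)=0$ is equivalent to \eqref{weak}. Writing $\cF'$ for the derivative of $\cF_\omega$ at $AU_1$, we have
\begin{equation}\label{split}
\cF_\omega(U)=A^2S+\cF'TZ+(T\bz)\cdot\nabla TZ,
\end{equation}
where $T\bz$ is the velocity of $TZ$. The operator $\cF'$ reverses $R$-parity.

\begin{lemma}\label{lem-N}
We have $\cN(Z)=L_\nu Z+A^2S+AF_\nu+\cR(Z)$. Here $F_\nu$ is independent of $Z$, has only resonant modes, and satisfies $|F_\nu|_*\le C\nu^{3/4}$. Moreover $|\cR(0)|_*\le CA^3$, and
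$$
|\cR(Z)-\cR(Z')|_*\le C\big(A+\nu^{-1/2}(\|Z\|_\nu+\|Z'\|_\nu)\big)\|Z-Z'\|_\nu.
$$
\end{lemma}

\begin{proof}
We change variables by $X$. The first term of \eqref{split} becomes $A^2S+O(A^3)$. By \eqref{straight}, the second becomes the inviscid part of $L_\nu Z$ plus
$$
O(A)(\omega\partial_\tau+y\partial_x)Z+O(A)Z+O(A^2)\nabla Z,
$$
which is bounded by $CA\|Z\|_\nu$ in $|\cdot|_*$. The third becomes $\mathsf P^t\,\bz\cdot\nabla(\mathsf PZ)$, and \eqref{Sob} applies to it.

The viscous term becomes $\nu\la\nabla(AU_1+Z),\nabla\Phi\ra$, up to an error bounded in $|\cdot|_*$ by $C\nu^{1/2}A(A+|Z|_0+|\nabla Z|_0)$. We set $\la F_\nu,\Phi\ra=\nu\la\nabla U_1,\nabla\Phi\ra$. Its bound follows from an integration by parts and the inequality $\|\Phi\|_{L^\infty}\le C\nu^{-1/4}(\|\Phi\|+\nu^{1/2}\|\nabla\Phi\|)$.
\end{proof}

\subsection{The mean flow}

On the mode $(0,0)$, the inverse of $L_\nu$ has size $\nu^{-1}$. We compensate for this by using test fields adapted to the Casimir invariants.

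An admissible mean field has the form $\Phi=(\chi'(y),0,\gamma(y))$, where $\chi'$ and $\gamma$ are odd functions of $y$ and $\chi(\pm1)=0$. We associate with it $\Phi^\sharp=\Phi-A(0,0,\zeta_1\chi')$, and replace the mean equation by
\begin{equation}\label{meaneq}
\la\cN(Z),\Phi^\sharp\ra=0\qquad\text{for all admissible mean fields }\Phi.
\end{equation}
The difference $\Phi^\sharp-\Phi$ has no mean. So this replacement is harmless once the other modes of $\cN(Z)$ vanish.

\begin{lemma}\label{lem-mean}
The equation \eqref{meaneq} can be written as $Z^0=\cM(Z)$, where $\|\cM(0)\|_\nu\le C\nu$ and
$$
\begin{aligned}
\|\cM(Z)-\cM(Z')\|_\nu\le{}&C(1+\nu^{-1}r_{\ne})\|(Z-Z')^{\ne}\|_\nu\\
&+C(\nu^{1/6}+\nu^{-1/2}r)\|Z-Z'\|_\nu.
\end{aligned}
$$
Here $r=\|Z\|_\nu+\|Z'\|_\nu$ and $r_{\ne}=\|Z^{\ne}\|_\nu+\|(Z')^{\ne}\|_\nu$.
\end{lemma}

\begin{proof}
We shall put \eqref{meaneq} in the form
$$
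\nu\int\partial_yZ^0\cdot\partial_y\Phi\,dy=\int(g_0\cdot\Phi+g_1\cdot\partial_y\Phi)\,dy.
$$
For given $g=(g_0,g_1)$, the admissible mean solution of this problem is bounded in $W^{1,p}$ by $C\nu^{-1}\|g\|_{L^p}$, for $p=1,2$. Its norm $\|\cdot\|_\nu$ is therefore at most
\begin{equation}\label{meansolve}
C\nu^{-1}\big(\|g\|_{L^1}+\nu^{1/3}\|g\|_{L^2}\big).
\end{equation}
It remains to identify $g$. The term $A^2S$ contributes nothing, because $T\Phi^\sharp$ is $R$-even. The viscous term gives the left-hand side, together with a contribution to $g$ that is bounded in $L^2$ by $C\nu A(A+|Z|_0+|\nabla Z|_0)$.

\medskip\noindent{\bf The linear inviscid term.} Put $Y=y\circ X^{-1}$, $\varrho=y+A\theta_1$ and $\tilde\zeta=\zeta_1\circ X^{-1}$. The field $T\Phi^\sharp$ has stream function $\chi(Y)$ and third component $\gamma(Y)-A\tilde\zeta\chi'(Y)$. Let $TZ$ have velocity $\bw$, vorticity $\zeta$ and third component $\theta$. We linearize \eqref{vort} and integrate by parts, using $\int\gamma(Y)\bw\cdot\nabla Y=0$. With $\chi$ and $\gamma$ evaluated at $Y$, the result is
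$$
\begin{aligned}
\la\cF'TZ,T\Phi^\sharp\ra=\int&\big(\zeta\chi'-\theta\gamma'+A\theta\tilde\zeta\chi''\big)D_AY+\theta\chi'\big(J\partial_xY+AD_A\tilde\zeta\big)\\
&+\gamma\,\bw\cdot\nabla(\varrho-Y)+A\chi'\,\bw\cdot\big(\zeta_1\nabla Y-\tilde\zeta\nabla\varrho\big).
\end{aligned}
$$
By \eqref{xi}, $Y-\varrho=O(A^2)$. By \eqref{straight}, $D_AY=O(A^2)$, and this function vanishes on the walls. Since $D_0\zeta_1+J\partial_x\theta_1=0$, we also have $J\partial_xY+AD_A\tilde\zeta=O(A^2)$. Thus every term carries a factor $A^2$.

One more integration by parts removes the derivative in $\zeta$. The contribution to $g$ is then bounded in $L^2$ by $CA^2|Z|_0$. The mean $Z^0$ is $R$-even and contributes nothing, so $Z$ may be replaced here by $Z^{\ne}$.

\medskip\noindent{\bf The quadratic term.} This term comes from the bilinear expression
$$
-\la\mathsf PZ',\bz\cdot\nabla(\mathsf P\Phi^\sharp)\ra.
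$$
By \eqref{Sob}, its contribution satisfies $\|g\|_{L^1}+\nu^{1/3}\|g\|_{L^2}\le C\|Z\|_\nu\|Z'\|_\nu$. At $A=0$ the expression is $-\la z_2Z',\partial_y\Phi\ra$. This vanishes if either $Z$ or $Z'$ is a mean field, because $z_2$ has no mean. In those cases the bound gains a factor $A$.

Inserting these contributions in \eqref{meansolve} proves the lemma.
\end{proof}

\subsection{The iteration}

\begin{proposition}\label{prop-fix}
For small $\nu$ there is an admissible $Z$, continuous in $(a,b,\omega_1,\beta)$, that satisfies \eqref{meaneq} and $Q\cN(Z)=0$. Moreover,
\begin{equation}\label{Zexp}
\|Z^{\ne}-A^2(U_2^\nu+\beta E)\|_\nu\le C\nu^{13/12},\qquad\|Z\|_\nu\le C\nu\Lambda^2.
\end{equation}
\end{proposition}

\begin{proof}
Write $Z=A^2\beta E+W+Z^0$ with $QW=W$. By Lemmas \ref{lem-N} and \ref{lem-mean}, we need a fixed point of
$$
W\mapsto-\cG\big(A^2S+AF_\nu+A^2\beta L_\nu E+\cR(Z)\big),\qquad Z^0\mapsto\cM(Z).
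$$
We use the norm $\|W\|_\nu+\Lambda^{-3}\|Z^0\|_\nu$, and work in the ball of radius $\nu\Lambda$. On this ball, $\|Z\|_\nu\le C\nu\Lambda^4$.

By Lemma \ref{lem-smooth} and Proposition \ref{prop-solver},
$$
\|\cG S+U_2^\nu\|_\nu\le C\nu^{1/6}\Lambda^{3/2},\qquad\|A\cG F_\nu\|_\nu\le C\nu^{1/2-1/6+3/4}=C\nu^{13/12}.
$$
Since $|L_\nu E|_*\le C\nu^{1/2}$, the other two sources are $O(\nu^{3/2}\Lambda^8)$. They contribute $O(\nu^{7/6}\Lambda^9)$ to $W$. So the new $W$ equals $A^2U_2^\nu+O(\nu^{13/12})$, and has norm $O(\nu\Lambda^{1/2})$. By Lemma \ref{lem-mean}, the new $Z^0$ has norm $O(\nu\Lambda^2)$. Hence the ball is mapped into itself.

The first component has Lipschitz constant $O(\nu^{1/6}\Lambda^5)$ with respect to $\|Z\|_\nu$. The second has Lipschitz constants $O(\Lambda)$ in $W$ and $O(\nu^{1/6})$ in $Z^0$. In the weighted norm, the map is thus a contraction with constant $O(\Lambda^{-2})$. For fixed $\nu$, the operators depend continuously on the parameters, and so does the fixed point.
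\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm-B}]
Let $Z$ be given by Proposition \ref{prop-fix}. It remains to solve the four real equations $\la\cN(Z),HV\ra=0$, $V\in\cK$.

\medskip\noindent{\bf Expansion of the equations.} Fix $V\in\cK$ and put $\Phi=HV$. Integrating by parts, we have $\la\cF'TZ,T\Phi\ra=\la Z,\Psi_A\ra$, where $\Psi_A$ is smooth in all variables, including $A$. Let $\dot T=\partial_AT|_{A=0}$. Expanding in $A$ and using \eqref{adj}, we find
$$
\la\cF'TZ,T\Phi\ra=A\big(\la BZ,\Phi\ra+\la L_0Z,\dot T\Phi\ra\big)+O(A^2|Z|_0).
$$
The quadratic term in \eqref{split} contributes $O(|Z|_0^2)$. The viscous term equals
$$
\nu A\la\nabla U_1,\nabla\Phi\ra+O\big(\nu A^2+\nu^{2/3}\|Z\|_\nu\big).
$$
By \eqref{Zexp}, all these errors are $o(A^3)$.

If $V$ is $R$-odd, we conclude that
\begin{equation}\label{lim-odd}
A^{-2}\la\cN(Z),HV\ra\to\la S,HV\ra.
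\end{equation}

If $V$ is $R$-even, then $\la S,T\Phi\ra=0$, and $Z^0$ does not contribute to the linear inviscid term. By \eqref{Zexp} and Lemma \ref{lem-smooth}, $A^{-2}Z^{\ne}$ tends to $U_2+\beta E$ against smooth fields. The field $L_0(U_2+\beta E)=-(1-\Pi)S$ is $R$-odd, and hence orthogonal to $\dot T\Phi$. Therefore
\begin{equation}\label{lim-even}
A^{-3}\la\cN(Z),HV\ra\to a^{-2}\la\nabla U_1,\nabla HV\ra+\la B(U_2+\beta E),HV\ra.
\end{equation}
Both limits are uniform in the parameters.

\medskip\noindent{\bf The limit equations.} The right-hand sides of \eqref{lim-odd} vanish exactly when $\Pi S=0$. These two equations involve only $(b,\omega_1)$, and have the nondegenerate solution \eqref{lock}.

In \eqref{lim-even} we take $V=U_1$ and $V=U[1,0]$, which span the $R$-even part of $\cK$ when $b\ne0$. Differentiating \eqref{triad} gives $\Pi BE=U[q,2\omega_1]$. At the point \eqref{lock}, formula \eqref{inner} then yields
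$$
\la BE,HU_1\ra=2cJ(q+2\omega_1b)=0,\qquad\la BE,HU[1,0]\ra=2cJq\ne0.
$$
The equation for $V=U_1$ thus reads
$$
a^{-2}\Gamma-G=0,\qquad\Gamma=\la\nabla U_1,\nabla HU_1\ra.
$$
By \eqref{damp} and Proposition \ref{prop-G}, it has the simple positive root $a_*=(\Gamma/G)^{1/2}$. The equation for $V=U[1,0]$ then determines $\beta$.

We have found a zero of the limit map at which the Jacobian is block triangular and invertible. We take a compact neighbourhood of this zero as the parameter set. By uniform convergence and Brouwer degree, the exact equations have a zero for every small $\nu$, and it can be chosen to converge to the limit zero.

\medskip\noindent{\bf Conclusion.} For these parameters $\cN(Z)=0$, so $U^\nu=AU_1+TZ$ solves \eqref{weak}. It is a bounded time-periodic weak solution in $L^\infty_\tau H^1$. It is therefore smooth, by the usual regularity theory for the Stokes and heat equations. By \eqref{Zexp} and \eqref{Sob},
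$$
\|TZ\|_{L^\infty}\le C\nu^{5/6}\Lambda^2,\qquad\|TZ\|_{L^\infty_\tau H^1}\le C\nu^{2/3}\Lambda^2.
$$
Hence $\nu^{-1/2}U^\nu\to U_*:=a_*U[1,1/\sqrt2]$. The right-going and left-going waves of wave number $\alpha$ have different ratios $\theta/\psi$, namely $1/(y-c)$ and $1/(y+c)$. They cannot cancel, so $U_*(\tau)\ne0$ for every $\tau$. Finally, $J\ge J_1$, and $J_1\ge J_0$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-K}]
Take $J$ and $\alpha$ from Theorem \ref{thm-B}. By \eqref{Ray}, we can choose $\vartheta\in(0,\pi/2)$ so that \eqref{Jf} holds. Set
$$
L_1=\frac{2\pi}{\alpha\cos\vartheta},\qquad L_3=\frac{2\pi}{\alpha\sin\vartheta},
$$
and define $\bv$ by \eqref{lift} from the solution with viscosity $\nu/\cos\vartheta$. The pressure is periodic because the two-dimensional pressure and the stream function are. The perturbation has zero mean by \eqref{sym}. The linear map from $(u,v,\theta)$ to $\bw^\nu$ in \eqref{lift} is invertible and independent of $\nu$. The remaining assertions therefore follow from the convergence in Theorem \ref{thm-B}.
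\end{proof}

\begin{thebibliography}{99}

\bibitem{AHMR} H. D. I. Abarbanel, D. D. Holm, J. E. Marsden and T. S. Ratiu, Nonlinear stability analysis of stratified fluid equilibria, \emph{Phil. Trans. R. Soc. Lond. A} 318 (1986).

\bibitem{AM} D. G. Andrews and M. E. McIntyre, An exact theory of nonlinear waves on a Lagrangian-mean flow, \emph{J. Fluid Mech.} 89 (1978).

\bibitem{BHS} S. A. Balbus, J. F. Hawley and J. M. Stone, Nonlinear stability, hydrodynamical turbulence, and transport in disks, \emph{Astrophys. J.} 467 (1996).

\bibitem{BG} J. M. Becker and R. H. J. Grimshaw, Explosive resonant triads in a continuously stratified shear flow, \emph{J. Fluid Mech.} 257 (1993).

\bibitem{BB} J. R. Booker and F. P. Bretherton, The critical layer for internal gravity waves in a shear flow, \emph{J. Fluid Mech.} 27 (1967).

\bibitem{CDW} M. Coti Zelati, A. Del Zotto and K. Widmayer, On the stability of viscous three-dimensional rotating Couette flow, preprint (2025).

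\bibitem{CN} M. Coti Zelati and M. Nualart, Limiting absorption principles and linear inviscid damping in the Euler--Boussinesq system in the periodic channel, \emph{Comm. Math. Phys.} 406 (2025).

\bibitem{Craik} A. D. D. Craik, Resonant gravity-wave interactions in a shear flow, \emph{J. Fluid Mech.} 34 (1968).

\bibitem{Deg} K. Deguchi, Linear instability in Rayleigh-stable Taylor--Couette flow, \emph{Phys. Rev. E} 95 (2017), 021102(R).

\bibitem{DD} K. Deguchi and M. Dong, Instability in centrifugally stable shear flows, \emph{J. Fluid Mech.} 1006 (2025), A13.

\bibitem{GGN} E. Grenier, Y. Guo and T. T. Nguyen, Spectral instability of characteristic boundary layer flows, \emph{Duke Math. J.} 165 (2016).

\bibitem{GN} E. Grenier and T. T. Nguyen, Green function for linearized Navier--Stokes around a boundary layer profile: near critical layers, arXiv preprint (2017).

\bibitem{Howard} L. N. Howard, Note on a paper of John W. Miles, \emph{J. Fluid Mech.} 10 (1961).

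\bibitem{JBSG} H. Ji, M. Burin, E. Schartman and J. Goodman, Hydrodynamic turbulence cannot transport angular momentum effectively in astrophysical disks, \emph{Nature} 444 (2006).

\bibitem{JG} H. Ji and J. Goodman, Taylor--Couette flow for astrophysical purposes, arXiv:2212.08741.

\bibitem{LL} G. Lesur and P.-Y. Longaretti, On the relevance of subcritical hydrodynamic turbulence to accretion disk transport, \emph{Astron. Astrophys.} 444 (2005).

\bibitem{Miles} J. W. Miles, On the stability of heterogeneous shear flows, \emph{J. Fluid Mech.} 10 (1961).

\bibitem{Mos} I. Mosqueira, Nonlinear energetics of hydrodynamic turbulence in Keplerian disks, arXiv:2612.02520.

\bibitem{Nagata} M. Nagata, Three-dimensional finite-amplitude solutions in plane Couette flow: bifurcation from infinity, \emph{J. Fluid Mech.} 217 (1990), 519--527.

\bibitem{NIST} F. W. J. Olver, D. W. Lozier, R. F. Boisvert and C. W. Clark (eds.), \emph{NIST Handbook of Mathematical Functions}, Cambridge University Press, 2010.

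\bibitem{ROC} F. Rincon, G. I. Ogilvie and C. Cossu, On self-sustaining processes in Rayleigh-stable rotating plane Couette flows and subcritical transition to turbulence in accretion disks, \emph{Astron. Astrophys.} 463 (2007).

\bibitem{SHRA} L. Shi, B. Hof, M. Rampp and M. Avila, Hydrodynamic turbulence in quasi-Keplerian rotating flows, arXiv:1703.01714.

\bibitem{Van} J. Vanneste, A nonlinear critical layer generated by the interaction of free Rossby waves, \emph{J. Fluid Mech.} 371 (1998).

\bibitem{Ver} G. Veronis, The analogy between rotating and stratified fluids, \emph{Annu. Rev. Fluid Mech.} 2 (1970).

\bibitem{Wilton} J. R. Wilton, On ripples, \emph{Phil. Mag.} 29 (1915).

\bibitem{ZZ} C. Zhai and W. Zhao, Stability threshold of the Couette flow for Navier--Stokes Boussinesq system with large Richardson number $\gamma^2>1/4$, \emph{SIAM J. Math. Anal.} 55 (2023).

\end{thebibliography}

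\end{document}
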